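\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[The optimal gradient exponent in two dimensions]{The optimal gradient H\"older exponent for nondivergence elliptic operators in two dimensions with large ellipticity ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

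\begin{abstract}
By a theorem of Morrey, solutions of planar elliptic equations in non-divergence form with measurable coefficients have H\"older continuous gradients. We determine the best exponent for every sufficiently large ellipticity ratio $K$, and show that the estimate holds at this exponent. This proves the conjecture of Baernstein and Kovalev for large $K$ and gives the optimal modulus of continuity for the gradient of the Green's function. For arbitrary $K$ we obtain an explicit lower bound for the exponent, which differs from the optimal one by $O(K^{-5/2})$.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $L$ be the operator
\[
Lu=\sum_{i,j=1}^2 a^{ij}D_{ij}u
\]
in an open subset of $\bR^2$. The coefficients are symmetric and measurable, and for some $K>1$ they satisfy
\begin{equation}\label{ell}
\abs{\xi}^2\le \sum_{i,j=1}^2 a^{ij}\xi_i\xi_j\le K\abs{\xi}^2 .
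\end{equation}
A solution is a function $u\in W^{2,2}_{\rm loc}$ with $Lu=0$ almost everywhere. We put
\[
M=K^{1/2}-K^{-1/2},\qquad \nu(\psi)=\tfrac12\Big(\abs{\sin\psi}+\sqrt{\sin^2\psi+4M^{-2}}\Big),
\]
and define $\alpha_K\in(0,1)$ by
\begin{equation}\label{alpha}
\int_0^{\pi/2}\frac{d\psi}{1+\alpha_KM^2\nu(\psi)^2}=\frac\pi4 .
\end{equation}
The number $1+\alpha_K$ is the least degree greater than one of a nonzero homogeneous solution, and $K\alpha_K\to3$ as $K\to\infty$; see the Appendix. The purpose of this article is to show that, when $K$ is large, no solution is less regular than this homogeneous one.

Dong and Kim \cite{DK} proved that the Green's function of $L$ and its first two derivatives obey the same bounds as for the Laplacian if the coefficients have Dini mean oscillation. It is natural to ask how much differentiability is left when no continuity is assumed. In higher dimensions solutions need not be Lipschitz \cite{Saf}. In the plane $u_x-iu_y$ is $K$-quasiregular, and hence $u\in C^{1,1/K}_{\rm loc}$. This goes back to Morrey \cite{Mor}; see also Nirenberg \cite{Nir} and \cite[Chapter 12]{GT}.

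The exponent $1/K$ is sharp for quasiregular maps, but Baernstein and Kovalev \cite{BK} found that it is not sharp for gradients. They proved the estimate with an exponent asymptotic to $(\sqrt{33}-3)/(2K)\approx1.37/K$, and conjectured that the best exponent is that of the extremal homogeneous solution, namely $\alpha_K$. Hou and Zhu \cite{HoZ} recently improved their lower bound. The optimal exponent has remained unknown; see the discussion in \cite{Gue}. In contrast, the sharp H\"older exponent for planar equations in divergence form was found by Piccinini and Spagnolo \cite{PS} in 1972, and the sharp integrability of the Green's function of $L$ by Astala, Iwaniec, and Martin \cite{AIM}.

Our main result is the following.

\begin{theorem}\label{thm1}
There is an absolute constant $K_0$ such that, if $K\ge K_0$ and $L$ satisfies \eqref{ell}, then every solution of $Lu=0$ in $B_1$ satisfies
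\begin{equation}\label{main}
\norm{u}_{C^{1,\alpha_K}(B_{1/2})}\le C(K)\norm{u}_{L^\infty(B_1)} .
\end{equation}
The exponent $\alpha_K$ cannot be increased.
\end{theorem}

The second theorem has no restriction on $K$ and loses a little in the exponent.

\begin{theorem}\label{thm2}
Let $K>1$ and let $\gamma_K$ be the root in $(0,1)$ of
\[
(1-\gamma)^2(3+\gamma)^2=M^2\gamma\,(3+6\gamma-\gamma^2).
\]
Then \eqref{main} holds with any $\gamma\in(0,\gamma_K)$ in place of $\alpha_K$ and with $C=C(K,\gamma)$. Moreover, $0\le\alpha_K-\gamma_K=O(K^{-5/2})$ as $K\to\infty$.
\end{theorem}

For $K=4$, for instance, the exponent of \cite{BK} is about $0.31$, whereas $\gamma_4\approx0.38$ and $\alpha_4\approx 0.40$. Theorem~\ref{thm1} will be deduced from a sharp decay estimate for the Hessian.

\begin{theorem}\label{thm3}
Let $K\ge K_0$, and let $u$ be real analytic near $\overline B_1$ with
\begin{equation}\label{saddle}
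\abs{D^2u}^2\le-(K+K^{-1})\det D^2u .
\end{equation}
Then $\int_{B_r}\abs{D^2u}^2\le C(K)\,r^{2\alpha_K}\int_{B_1}\abs{D^2u}^2$ for $0<r<1$.
\end{theorem}

Here is the idea of the proof. A weighted $L^2$ identity gives Theorem~\ref{thm2}. It also shows that a solution which decays no faster than $r^{1+\alpha_K}$ stays close to the extremal homogeneous solution $U$ over long ranges of scales. To compare it with $U$ exactly, we integrate \eqref{saddle} against a weight $b$ that comes from the adjoint of the equation linearized at $U$. This weight has a corner on the nodal lines of $U$, which produces a large term of the wrong sign. We remove this term by Steiner symmetrization of the derivative of $u$ normal to each nodal line. The remaining errors are of lower order and are absorbed by a three-interval inequality for a limiting heat equation.

The use of Fourier series in this problem is taken from \cite{BK}. Estimates for the Hessian with power weights go back to Cordes \cite{Cor}, and Huang and Zhu \cite{HuZ} recently used such estimates to find the sharp exponent for autonomous Beltrami equations. Our symmetrized function is a version of Baernstein's star function, and the computation on its level sets is that of P\'olya and Szeg\H o; see \cite{Bae}. Three-interval arguments are modeled on Simon's work \cite{Sim}.

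We record three consequences of Theorem~\ref{thm1} for $K\ge K_0$. First, let $G$ be the Green's function of $L$ in a disc $\Omega$, taken positive; see \cite{Bau}. It is a solution away from the pole, so \eqref{main} and the Harnack inequality give
\[
\abs{D_zG(z,w)-D_zG(z',w)}\le C(K)\,\frac{G(z,w)}{d}\Big(\frac{\abs{z-z'}}{d}\Big)^{\alpha_K},\qquad \abs{z-z'}\le \frac d4,
\]
where $d$ is the distance from $z$ to $\partial\Omega\cup\{w\}$. No larger exponent is possible, because near the origin $U$ is the Green potential of a function supported away from the origin. Second, by scaling, an entire solution that is $o(\abs z^{1+\alpha_K})$ at infinity is affine, and $U$ shows that this growth is optimal. Third, by taking difference quotients, $W^{2,2}_{\rm loc}$ solutions of planar equations $F(D^2u)=0$ with ellipticity ratio $K$ are of class $C^{2,\alpha_K}$. We do not claim that this last exponent is sharp.

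Our proof does not settle the conjecture for $1<K<K_0$. It uses a compactness argument, and we have not estimated $K_0$.

\section{Notation}

We write $z=(x,y)=re^{i\theta}$, $s=\log r$, and
\[
\Lambda=K+K^{-1}=M^2+2,\qquad J(u)=-\det D^2u .
\]
Matrices carry the scalar product $X:Y=\operatorname{tr}XY^T$, and $\dv^2\mathbf m=\sum D_{ij}m^{ij}$. A function is a solution for some $L$ satisfying \eqref{ell} if and only if $\abs{D^2u}^2\le\Lambda J(u)$ almost everywhere. In that case $\nabla u$ is open or constant, being the conjugate of a quasiregular map. Thus it maps each disc into the convex hull of the image of its boundary. We refer to this as the maximum principle for the gradient. Recall that
\begin{equation}\label{null}
\begin{gathered}
J(u+v)=J(u)-\cof D^2u:D^2v+J(v),\\
\int\phi\, J(v)=\frac12\int(\cof D^2\phi)\nabla v\cdot\nabla v\qquad(\phi\in C_c^2).
\end{gathered}
\end{equation}

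Let $H[u]$ be the matrix of $rD^2u$ in the frame $e_r,e_\theta$. If $u=rg(s,\theta)$, then
\begin{equation}\label{polar}
\nabla u=(g+g_s)e_r+g_\theta e_\theta,\qquad
H[u]=\begin{pmatrix}g_s+g_{ss}&g_{s\theta}\\ g_{s\theta}&g_{\theta\theta}+g+g_s\end{pmatrix},
\end{equation}
and $\partial_\theta\nabla u=H_{12}e_r+H_{22}e_\theta$. By Stokes' theorem,
\begin{equation}\label{area}
E(s):=\int_{B_{e^s}}J(u)=-\frac12\int_0^{2\pi}\nabla u\wedge\partial_\theta\nabla u\,d\theta .
\end{equation}

In the octant $0\le y\le x$ we put $\tau=y/x$ and $\rho=(\tau^2+4M^{-2})^{1/2}$. We extend $\rho$ by reflection in the axes and the diagonals. We write $f=O_*(\rho^k)$ if $\abs{\partial_\tau^jf}\le C_j\rho^{k-j}$ for all $j\ge0$, with $C_j$ independent of $K$. The symbol $o(1)$ stands for a quantity bounded by a function of $K$ alone that tends to zero as $K\to\infty$. From now on $\alpha=\alpha_K$. The following lemma is proved in the Appendix.

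\begin{lemma}\label{lemU}
There are functions $U\not\equiv0$ and $b\ge0$ on $\bR^2\setminus\{0\}$, homogeneous of degrees $1+\alpha$ and $-2\alpha$, smooth in each closed quadrant and symmetric in $x$ and $y$, with the following properties.
\begin{enumerate}
\item[(i)] $U$ is odd and $b$ is even in each variable, $U\in C^{1,1}_{\rm loc}$, and $\abs{D^2U}^2=\Lambda J(U)$. The matrix
\[
\ba=-b\,(\Lambda\cof D^2U+2D^2U)
\]
is locally Lipschitz, $\ba:D^2U=0$, and $\dv^2\ba=0$ in $\bR^2\setminus\{0\}$.
\item[(ii)] For large $K$ we have $\alpha\Lambda=3+O(K^{-1})$. On the unit circle, $\nabla U$ converges uniformly to $\Gamma(\theta)=(\sin^3\theta,\cos^3\theta)$ and $H[U]$ converges uniformly to $H_\infty=\diag(0,-\frac32\sin2\theta)$. Each of $\nabla U-\Gamma$, $H[U]-H_\infty$, $bH[U]-H_\infty$ is $O(K^{-3/4})$ in $L^2(d\theta)$.
\item[(iii)] For large $K$, on the segment $x=1$, $0\le\tau\le1$,
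\begin{gather*}
b=O_*(1),\quad U_{yy}=O_*(\rho),\quad U_{xy}=O_*(\rho^2),\quad U_{xx}=O_*(\rho^3),\\
-U_{yy}=\big(\tfrac32+o(1)+O(\rho^2)\big)(\tau+\rho),\qquad b=\big(1+o(1)+O(\rho^2)\big)\,\tau/\rho,\\
\Lambda b_\tau=(4+o(1))\rho^{-3}+O(\rho^{-1}),\qquad \Lambda b_{\tau\tau}=-(12+o(1))\tau\rho^{-5}+O(\rho^{-2}).
\end{gather*}
\end{enumerate}
\end{lemma}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We first derive Theorem~\ref{thm1} from Theorem~\ref{thm3}. Let $u$ be a solution near a closed disc $\overline B$. Convolving the coefficients with the heat kernel gives operators $L_n$ with analytic coefficients that satisfy \eqref{ell}. Let $L_nu_n=0$ in $B$ with $u_n-u\in W^{2,2}(B)\cap W^{1,2}_0(B)$. By the Bernstein--Talenti estimate \cite{Tal},
\[
\norm{D^2(u_n-u)}_{L^2(B)}\le C(K)\norm{(L-L_n)u}_{L^2(B)}\to0 .
\]
The $u_n$ are analytic in $B$, so the decay estimate of Theorem~\ref{thm3} holds for $u$ in every interior disc. Morrey's lemma \cite[Theorem 7.19]{GT} and the interior $W^{2,2}$ estimate yield \eqref{main}. The function $U$ is a solution in $\bR^2$, and it shows that the exponent is optimal.

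We turn to Theorem~\ref{thm2}. By the same argument, it suffices to prove the decay estimate with exponent $2\gamma$ for $u$ as in Theorem~\ref{thm3}. Let $g_k(s)$, $k\ge0$, be the component of $g=u/r$ of angular frequency $k$, regarded as a vector in $L^2(d\theta)$. By \eqref{polar} and \eqref{area}, $\int\abs{H[u]}^2d\theta=\sum h_k$ and $E=\sum E_k$, where
\begin{align*}
h_k&=\abs{g_k''+g_k'}^2+2k^2\abs{g_k'}^2+\abs{g_k'-(k^2-1)g_k}^2,\\
2E_k&=(k^2-1)(\abs{g_k}^2+2g_k\cdot g_k')-\abs{g_k'}^2 .
\end{align*}
Note that $-h_k\le 2E_k\le0$ for $k=0,1$. Let $\gamma\in(0,1)$, and for $k\ge2$ put $f_k=e^{-\gamma s}g_k$. Expanding the squares gives
\[
e^{-2\gamma s}(h_k-2\gamma\Lambda E_k)=\abs{f_k''}^2+b_k\abs{f_k'}^2+c_k\abs{f_k}^2+\cB_k',
\]
where $b_k=2+2\gamma+2\gamma^2+2k^2+\gamma\Lambda$,
\[
c_k=\big(k^2-(1+\gamma)^2\big)^2-\gamma M^2\big((1+2\gamma)(k^2-1)-\gamma^2\big),
\]
and $\cB_k$ is a linear combination of $\abs{f_k}^2$, $f_k\cdot f_k'$, $\abs{f_k'}^2$ with
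\[
\abs{\cB_k}\le C(\abs{f_k'}^2+k^2\abs{f_k}^2)\le Ce^{-2\gamma s}h_k .
\]
Here $C$ depends only on an upper bound for $\gamma\Lambda$. Put $\cE=e^{-2\gamma s}E$ and $\cB=\sum_{k\ge2}\cB_k$. Since $E'=\int r^2J(u)\,d\theta$, we obtain
\begin{equation}\label{ident}
(\Lambda\cE-\cB)'=\cD+c_2\abs{f_2}^2,
\end{equation}
where
\begin{multline*}
\cD=e^{-2\gamma s}\Big(\int r^2\big(\Lambda J(u)-\abs{D^2u}^2\big)d\theta+\sum_{k\le1}(h_k-2\gamma\Lambda E_k)\Big)\\
+\sum_{k\ge2}\big(\abs{f_k''}^2+b_k\abs{f_k'}^2\big)+\sum_{k\ge3}c_k\abs{f_k}^2 .
\end{multline*}

If $\gamma<\gamma_K$, then $c_2>0$. The quotient $(m-2\gamma-\gamma^2)^2/((1+2\gamma)m-\gamma^2)$ increases for $m\ge3$, so $c_k>0$ for all $k\ge2$, and in fact $c_k\ge c(K,\gamma)k^4$. Hence the right side of \eqref{ident} is at least $c\,e^{-2\gamma s}\int\abs{H[u]}^2d\theta$. Both $\cE$ and $\cB$ vanish at $s=-\infty$. We integrate up to $s_1$ and average over $s_1\in(-1,0)$ to get
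\[
\int_{B_{1/e}}\abs z^{-2\gamma}\abs{D^2u}^2\le C\int_{B_1}\abs{D^2u}^2,
\]
which implies the required decay.

Now let $K$ be large and $\gamma=\alpha$. Since $\alpha\Lambda\to3$, we have $c_k\asymp k^4$ for $k\ge3$, uniformly in $K$. Apply \eqref{ident} to $U$. The $f_k$ are constant and there are no frequencies $0$ and $1$, so $\sum_{k\ge2}c_k\abs{f_k}^2=0$. By Lemma~\ref{lemU}(ii), $\abs{f_2}\asymp1$ and $\sum_{k\ge3}k^4\abs{f_k}^2\le CK^{-3/2}$. Therefore
\begin{equation}\label{c2}
-CK^{-3/2}\le c_2\le0\qquad\text{when }\gamma=\alpha .
\end{equation}
As $\partial_\gamma c_2\le-3M^2$ on $(0,1)$, this gives $0\le\alpha-\gamma_K\le CK^{-5/2}$. \qed

\section{Proof of Theorem \ref{thm3}}

In the rest of the proof $K$ is large, and constants are independent of $K$ and $u$ unless otherwise indicated. We may assume that $u$ is not affine. We use \eqref{ident} with $\gamma=\alpha$, and the slow variable
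\[
t=\alpha\log r .
\]
The substitution $u\mapsto R^{-1-\alpha}u(R\,\cdot)$ translates $t$ and fixes $U$. All quantities below are compatible with it, so an estimate near $t=j$ need only be proved for $j=0$, where $r^\alpha\asymp1$.

\subsection{An almost monotone quantity}
Fix a smooth nonincreasing function $Z$ with $Z=1$ on $(-\infty,\frac14]$ and $Z=0$ on $[\frac34,\infty)$. For a function $f$ of $t$, put $\langle f\rangle_{t_0}=-\int Z'(t-t_0)f\,dt$. Define
\[
F(t)=\langle\cE-\cB/\Lambda\rangle_t,\qquad t\le-1 .
\]
It is quadratic in $u$, and is unchanged by rotations and by adding affine functions to $u$. The formulas of the previous section give
\begin{equation}\label{Ef2}
2\cE=(3+O(\alpha))\abs{f_2}^2+O(\abs{f_2}\sqrt{\cD}+\cD),\qquad \abs{f_2}^2+\abs\cB\le C(\cE+\cD).
\end{equation}
Thus $\langle\cE\rangle_t\le 2F(t)+C\langle\cD\rangle_t$, and by \eqref{ident} and \eqref{c2},
\begin{equation}\label{mono}
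F'(t)\ge\tfrac14\langle\cD\rangle_t-CK^{-3/2}F(t).
\end{equation}
Since $F(-\infty)=0$, we have $F\ge0$. If $F$ vanished somewhere, then $\cD$ and $\cE$ would vanish near $-\infty$ and $u$ would be affine. So $F>0$, and for integers $i\le-2$,
\begin{equation}\label{incr}
\Delta_i:=\log F(i+1)-\log F(i)\ge-CK^{-3/2}.
\end{equation}
We must show that these losses do not accumulate.

Let $K^{-3/2}\le\epsilon\le K^{-5/4}$. We call an integer $j\le-22$ \emph{$\epsilon$-good} if $\Delta_i\le\epsilon$ for $\abs{i-j}\le20$, and \emph{good} if it is $K^{-5/4}$-good. A \emph{normalization} of $u$ is a function
\[
\hat u(z)=A\,u(e^{i\varphi}z)+\ell\cdot z,\qquad A>0,\quad\varphi\in\bR,\quad\ell\in\bR^2,
\]
and $A$ is its \emph{amplitude}. It satisfies \eqref{saddle} as well.

\begin{lemma}\label{lemclose}
If $j$ is $\epsilon$-good, there is a normalization $\hat u$ such that $v=\hat u-U$ satisfies
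\[
\int_{j-10}^{j+10}e^{-2t}\!\int\big(\abs{\nabla v}^2+\abs{H[v]}^2\big)\,d\theta\,dt\le C\epsilon,\qquad \sup_{\abs{t-j}\le10}e^{-t}\abs{\nabla v}=o(1).
\]
\end{lemma}

\begin{proof}
Let $j=0$, $F(0)=1$, and $\nabla u(0)=0$. By \eqref{mono}, $F=1+O(\epsilon)$ on $[-20,20]$ and $\int_{-19}^{19}\cD\,dt\le C\epsilon$. In particular the integral of $\cD$ with respect to $s$ over this range is $O(K^{-1/4})$. Since $E$ is nondecreasing, $E\asymp1$ for $\abs t\le15$.

Identify $\bR^2$ with $\mathbb C$ and write $g_2=\operatorname{Re}(\bar\xi e^{2i\theta})$, where $\xi=\xi(s)$. Every unit interval in $s$ contains a point where $\cD=o(1)$, and $\abs{f_2'}^2\le\cD$. Hence, by \eqref{Ef2}, $\abs\xi\asymp1$ for $\abs t\le14$, and $\xi$ has oscillation $o(1)$ on unit intervals in $s$. For fixed $\xi$, the gradient of $rg_2$ is
\[
\Gamma_\xi(\theta)=\tfrac32\xi e^{-i\theta}-\tfrac12\bar\xi e^{3i\theta}.
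\]
It runs clockwise around an astroid $\Omega_\xi$ of area $\frac{3\pi}2\abs\xi^2$. If $n$ is the outer normal of $\Omega_\xi$, then $\Gamma_\xi\cdot n=\abs{g_2}=\frac13\abs{\Gamma_\xi'}$.

Let $\ell(s)$ be the mean of $\nabla u$ on the circle, and let $\sigma=(\cD+K^{-2})^{1/2}$. By the definition of $\cD$, on each circle
\begin{equation}\label{circle}
\begin{gathered}
\norm{H[u]-\diag(0,-3g_2)}_{L^2}+\norm{\nabla u-\ell-\Gamma_\xi}_{H^1}\le C\sigma,\\
\norm{\Lambda r^2J(u)-\abs{\Gamma'_\xi}^2}_{L^1}\le C(\sigma+\sigma^2).
\end{gathered}
\end{equation}
The maximum principle for the gradient gives $\abs{\nabla u}\le C$ for $t\le13$.

It remains to control the drift of $\ell$ and $\xi$. For a polynomial $\phi$ let $m_\phi(t)=\int_{B_r}\phi(\nabla u)J(u)$. By Stokes' theorem this is a line integral over $\nabla u(\partial B_r)$. Hence, for $\abs t\le13$,
\[
m_\phi=\int_{\ell+\Omega_\xi}\phi+O(\sigma),\qquad m_\phi'=\frac13\int\phi(\ell+\Gamma_\xi)\abs{\Gamma_\xi'}^2d\theta+O(\sigma+\sigma^2).
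\]
For $\phi(p)=1$ and $\phi(p)=p$, the divergence theorem and symmetry give $m_\phi'=2m_\phi+O(\sigma+\sigma^2)$, so $m_\phi(t)=e^{2t}m_\phi(0)+O(\sqrt\epsilon)$. Taking the quotient, we find $\ell=\ell_*+O(\sigma+\sqrt\epsilon)$ with a constant $\ell_*$. For $\phi(p)=(p-\ell_*)^4$ we find in the same way that $m_\phi(t)=e^{6t}m_\phi(0)+O(\sqrt\epsilon)$. Now $\int_{\Omega_\xi}p^4=c\,\xi^2\abs\xi^4$, and $c\ne0$ because the radius of the astroid decreases strictly from a cusp to the middle of a side. It follows that $\xi=\pm e^t\xi_*+O(\sigma+\sqrt\epsilon)$ with $\abs{\xi_*}\asymp1$. The sign can be taken constant, by the small oscillation of $\xi$.

Normalize $u$ so that $\ell_*=0$ and $\xi_*=i/2$. Then $\Gamma_{\xi_*}=\Gamma$, and the first assertion follows from \eqref{circle} and Lemma~\ref{lemU}(ii), even on $[-13,13]$. In particular $\nabla v$ is $O(\sqrt{K\epsilon})=o(1)$ in $H^1$ on each dyadic annulus rescaled to unit size. Given $\eta>0$, each point of the rescaled annulus is the center of a circle of radius between $\eta$ and $2\eta$ on which $\abs{\nabla v}\le C_\eta\, o(1)$. Since $\nabla U$ is uniformly Lipschitz there, the maximum principle for the gradient gives $\abs{\nabla v}\le C\eta+C_\eta\, o(1)$ at the center. This proves the second assertion.
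\end{proof}

\subsection{Distance to the extremal solution}
Let $S_\eta=\{x>0,\ \abs y<\eta x\}$, and let $\cC_\eta$ be the union of its four rotations by multiples of $\pi/2$. We fix a small absolute constant $\delta>0$, subject to the requirements in Sections~\ref{secA} and \ref{secB}. Let $\nabla'v=\nabla v$ outside $\cC_\delta$. In each sector of $\cC_\delta$, let $\nabla'v$ be the derivative normal to the axis of that sector, so that $\nabla'v=v_y$ in $S_\delta$. For an interval $I$ put
\[
\norm v_I^2=\int_Ie^{-2t}\!\int\abs{\nabla'v}^2\,d\theta\,dt .
\]
If $I'$ is a fixed interval compactly contained in the interior of $I$, there is a constant $c=c(v)$ such that
\begin{equation}\label{poinc}
\int_{I'}e^{-2t}\!\int r^{-2}\abs{v-c}^2\,d\theta\,dt\le C\norm v_I^2 .
\end{equation}
Indeed, the Poincar\'e inequality on $\{e^k<r<e^{k+2}\}$ holds with $\nabla'v$ on a slightly larger annulus, because one can cross each sector of $\cC_\delta$ along normal segments. Consecutive mean values differ by at most $Ce^k$ times the local quadratic mean of $\nabla'v$. We take for $c$ the innermost mean value and apply Young's inequality for sums.

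We shall compare different normalizations. Suppose that $0$ is good, and let $I\subset[-10,10]$ have length at least one. We have
\[
\norm{A\,U(e^{i\varphi}\cdot)+\ell\cdot z-U}_I\ge c\big(\abs{Ae^{2i\varphi}-1}+\abs\ell\big)-(1+A)\,o(1),
\]
as one sees on replacing $\nabla U$ by $e^t\Gamma$. So a normalization $\hat u$ with $\norm{\hat u-U}_I=o(1)$ has parameters within $o(1)$ of those in Lemma~\ref{lemclose}, up to the rotation by $\pi$. That rotation preserves all our quantities, and we ignore it. In particular both expressions in Lemma~\ref{lemclose} are $o(1)$ for $\hat u$. Let $h=(a,\varphi,\ell)=o(1)$ and $\check u=(1+a)\hat u(e^{i\varphi}\cdot)+\ell\cdot z$. Differentiating in the parameters gives
\begin{equation}\label{tangent}
\norm{\check u-\hat u-\cT h}_{[-10,10]}=o(1)\abs h,\qquad \cT h:=aU+\varphi\,\partial_\theta U+\ell\cdot z .
\end{equation}
Since $\norm{\cT h}_I\asymp\abs h$, we obtain
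\begin{equation}\label{param}
\abs h+\norm{\check u-\hat u}_{[-10,10]}\le C\big(\norm{\hat u-U}_I+\norm{\check u-U}_I\big).
\end{equation}

For good $j$, let $u_j$ be a normalization that minimizes $\norm{\hat u-U}_{[j-1,j+1]}$, let $A_j$ be its amplitude, and put
\[
n_j=\norm{u_j-U}_{[j-1,j+1]},\qquad\cN_j=\norm{u_j-U}_{[j-3,j+3]} .
\]
Then $n_j^2\le C\epsilon$ if $j$ is $\epsilon$-good. If $j-2,\dots,j+2$ are good, \eqref{param} on the overlaps gives
\begin{equation}\label{Nn}
\cN_j\le C\sum_{\abs{i-j}\le2}n_i .
\end{equation}

\subsection{A linear substitute for $F$}
Fix a smooth positive function $\varrho$ on $\bR^2\setminus\{0\}$ that is homogeneous of degree one, has the symmetries of the square, and equals $x$ in $S_{3\delta}$. Put $Z_i=Z(\alpha\log\varrho-i)$ and
\[
\cW_i(v)=\alpha\int v\,k_i,\qquad k_i=\dv^2(Z_i\ba)=\ba:D^2Z_i+2\dv\ba\cdot\nabla Z_i .
\]
The kernel $k_i$ is supported in $i+\frac15\le t\le i+\frac45$. It is odd in $x$ and in $y$, so $\cW_i$ annihilates affine functions and $\partial_\theta U$. The number $W=\cW_i(U)$ is independent of $i$. By Lemma~\ref{lemU}(iii), $\abs\ba+r\abs{\nabla\ba}\le CKr^{-1-\alpha}$, and hence $\abs{k_i}+r\abs{\partial_rk_i}\le Cr^{-3-\alpha}$. It follows from \eqref{poinc} that
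\begin{equation}\label{Wbound}
\abs{\cW_i(v)}+\abs{\cW_i(\partial_\theta v)}\le C\norm v_{[i,i+1]} .
\end{equation}
For the second term we write $\partial_\theta v=r^2v_y/x-rv_r\tan\theta$ in $S_\delta$ and integrate by parts in $r$.

\begin{lemma}\label{lemW}
We have $W=9\pi/4+O(K^{-3/4})$. For good $i$ put $w_i=\log(\cW_i(u_i)/A_i)$.
\begin{enumerate}
\item[(i)] If $\hat u$ is a normalization with amplitude $A$ and $\sigma=\norm{\hat u-U}_{[i,i+1]}=o(1)$, then $\log(\cW_i(\hat u)/A)=w_i+O(\sigma^2+n_i^2)$.
\item[(ii)] If $i$ is $\epsilon$-good, then $\log F(i)=2w_i+c_K+O(\epsilon)$, where $c_K$ depends only on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i=0$. Integration by parts gives
\[
\cW_0(v)=-\alpha\int\ba:(vD^2Z_0+2\nabla Z_0\otimes\nabla v).
\]
By Lemma~\ref{lemU}(ii), $r^{1+\alpha}\ba/\Lambda=\frac32\sin2\theta\,e_r\otimes e_r+O(K^{-3/4})$ in $L^2(d\theta)$. We subtract the constant in \eqref{poinc} from $v$ and integrate the term containing $\partial_r^2Z_0$ by parts. This yields
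\begin{equation}\label{Wlin}
\cW_0(v)=3\mathcal L(v)+O(K^{-3/4})\norm{\nabla v}_{L^2(dt\,d\theta)},\qquad \mathcal L(v)=\Big\langle\int\tfrac32\sin2\theta\,e^{-t}v_r\,d\theta\Big\rangle_0,
\end{equation}
where the norm is over $0<t<1$. Taking $v=U$ gives the value of $W$.

By \eqref{Wbound} and \eqref{tangent}, for small $\varphi$,
\[
\frac d{d\varphi}\cW_0\big(u_0(e^{i\varphi}\cdot)\big)=\cW_0\big(\partial_\theta(u_0(e^{i\varphi}\cdot)-U)\big)=O(n_0+\abs\varphi).
\]
The angle between $\hat u$ and $u_0$ is $O(\sigma+n_0)$ by \eqref{param}, and (i) follows.

For (ii), let $\hat u=U+v$ be as in Lemma~\ref{lemclose}. Denote by $F_{\hat u}$ and $F_U$ the values of $F(0)$ for $\hat u$ and $U$. Expanding \eqref{area} and $\cB$ about $U$, and using $K^{-3/4}\le\sqrt\epsilon$, we get
\[
F_{\hat u}=F_U+\mathcal L(v)+O(\epsilon),\qquad F_U=3\pi/8+O(K^{-3/4}),\qquad\mathcal L(v)=O(\sqrt\epsilon).
\]
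Together with \eqref{Wlin}, this shows that $\log(F_{\hat u}/F_U)$ and $2\log(\cW_0(\hat u)/W)$ both equal $\frac8{3\pi}\mathcal L(v)+O(\epsilon)$. Now use $F_{\hat u}=A^2F(0)$ and (i).
\end{proof}

\subsection{Conclusion of the proof}
For a symmetric matrix $X$ with $\abs X^2\le-\Lambda\det X$, put
\[
e_0(z;X)=-\Lambda\det X-\abs X^2+\abs{X-D^2U(z)}^2 .
\]
If $u=U+v$ satisfies \eqref{saddle}, we write $e_0(z)=e_0(z;D^2u(z))$. Then
\begin{equation}\label{e0}
\abs{D^2v}^2\le e_0=\Lambda\big(J(u)-J(U)\big)-2D^2U:D^2v .
\end{equation}
The next lemma is the main step.

\begin{lemma}\label{lemA}
There is a constant $C_0$ with the following property. Let $u=U+v$ be analytic and satisfy \eqref{saddle} and $\abs{\nabla v}=o(1)$ for $\abs t\le4$. Put
\[
\cN=\norm v_{[-3,3]},\qquad\cS=\cW_2(u)-\cW_{-3}(u)+C_0\cN^2 .
\]
Then $\cS\ge\cN^2$. Moreover, for $0<\eta<\delta/4$ and $K\ge K(\eta)$,
\begin{gather}
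\alpha\int_{\{\abs t\le2\}\setminus\cC_\eta}e_0\le C\cS,\label{Aa}\\
\alpha\int_{\abs{\alpha\log x}\le2}x^{-2}\inf_{c\in\bR}\int_{\abs y<\eta x}\abs{v_y-c}^2\,dy\,dx\le C\eta^2\cS,\label{Ab}
\end{gather}
where $C$ is independent of $\eta$. The analogue of \eqref{Ab} holds in the other three sectors.
\end{lemma}

For good $j$, the lemma applies to $u_j$ after scaling. Thus
\[
\cS_j:=\cW_{j+2}(u_j)-\cW_{j-3}(u_j)+C_0\cN_j^2\ge\cN_j^2 .
\]

\begin{lemma}\label{lemB}
If $j-1$, $j$, $j+1$ are good, then $n_j^2\le\frac14(n_{j-1}^2+n_{j+1}^2)+o(1)\,\cS_j$.
\end{lemma}

We postpone the proofs of these lemmas and finish the proof of the theorem. Let $\epsilon=K^{-11/8}$. Call $i$ \emph{bad} if $\Delta_i>K^{-5/4}$, and call $j\le-42$ \emph{calm} if $\Delta_i\le\epsilon$ for $\abs{i-j}\le40$. Suppose that $j_0<j_1$ are calm and that no bad index lies between them. We claim that
\begin{equation}\label{run}
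\log F(j_1)-\log F(j_0)\ge-C\epsilon,
\end{equation}
with $C$ independent of $j_1-j_0$.

All indices in $[j_0-20,j_1+20]$ are good, and those within $20$ of $j_0$ or $j_1$ are $\epsilon$-good. By \eqref{Wbound}, $\cW_{j+2}(u_j)$ and $\cW_{j-3}(u_j)$ equal $W+O(\cN_j)$. Lemma~\ref{lemW}(i) and \eqref{Nn} therefore give
\[
\cS_j\le W(w_{j+2}-w_{j-3})+C\sum_{\abs{i-j}\le3}n_i^2 .
\]
We sum over $j_0\le j\le j_1$. Near the two ends $n_i^2\le C\epsilon$, and consecutive $w_i$ differ by $O(\epsilon)$ by Lemma~\ref{lemW}(ii). Hence
\[
\sum\cS_j\le5W(w_{j_1}-w_{j_0})+C\sum n_j^2+C\epsilon .
\]
Summing Lemma~\ref{lemB} gives $\sum n_j^2\le o(1)\sum\cS_j+C\epsilon$. Since $\cS_j\ge0$, we conclude for large $K$ that $w_{j_1}-w_{j_0}\ge-C\epsilon$. This is \eqref{run}, by Lemma~\ref{lemW}(ii).

If none of $81$ consecutive indices is calm, then $\Delta_i>\epsilon$ for one of them, and the sum of their $\Delta_i$ is positive by \eqref{incr}. So $\sum\Delta_i\ge-CK^{-3/2}$ over any interval without calm indices. Now take an interval without bad indices, and split it at its first and last calm index, if there are any. By \eqref{run}, $\sum\Delta_i\ge-CK^{-11/8}$ over this interval. Each bad index contributes more than $K^{-5/4}$, which exceeds this loss when $K$ is large. Thus $\sum\Delta_i\ge-CK^{-11/8}$ over every interval, and
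\[
F(t)\le2F(-1)\le C(K)\int_{B_1}\abs{D^2u}^2\qquad(t\le-1).
\]
By \eqref{mono}, each unit interval in $(-\infty,-1]$ contains a point $t$ with $\langle\cD\rangle_t\le CF(-1)$, and there $\langle\cE\rangle_t\le CF(-1)$. Since $E$ is nondecreasing, $E(s)\le Ce^{2\alpha s}F(-1)$ for $\alpha s\le-2$. By \eqref{saddle}, this proves the theorem. \qed

\section{Proof of Lemma \ref{lemA}}\label{secA}

Rotation by $\pi/2$ changes the sign of $U$. We therefore describe the construction in $S_{3\delta}$ only, and transfer it to the other three sectors by rotating $u$ and changing its sign. The symbol $\sum_S$ denotes the sum over the four sectors. Constants in $O(\delta)$ and $O(\delta^2)$ are absolute. Other constants may depend on $\delta$, except in Step 4.

Let $\zeta=Z_2-Z_{-3}$. It equals $1$ for $\abs t\le2.2$, vanishes for $\abs t\ge2.8$, and depends only on $x$ in $S_{3\delta}$. Let $\chi(\tau)$ be smooth, even, and nonincreasing in $\abs\tau$, with $\chi=1$ for $\abs\tau\le\delta$ and $\chi=0$ for $\abs\tau\ge2\delta$.

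Choose a function $q=O(\delta^2)$ that is homogeneous of degree zero, has the symmetries of the square, is smooth off the axes, vanishes outside $\cC_{3\delta}$, and equals $U_{xx}/U_{yy}$ in $S_{2\delta}$. This is done with a fixed cutoff. Put $\beta=(\Lambda+2q)b$. Since $qb=O_*(\rho^2)$, the formulas for $\Lambda b_\tau$ and $\Lambda b_{\tau\tau}$ in Lemma~\ref{lemU}(iii) also hold for $\beta_\tau$ and $\beta_{\tau\tau}$ when $\tau\le2\delta$. Define
\[
e(z;X)=b\,e_0(z;X)-2qb\det(X-D^2U)=(1+O(\delta^2))\,b\,e_0(z;X).
\]
For $X=D^2u$ we write simply $e$. By \eqref{null} and \eqref{e0},
\begin{equation}\label{e}
e=\ba:D^2v+\beta J(v)=\beta\big(J(u)+J(U)\big)+\mathbf n:D^2u,
\end{equation}
where $\mathbf n=\ba+\beta\cof D^2U=2b(q\cof D^2U-D^2U)$. The purpose of $q$ is that
\[
n^{11}=0,\qquad n^{22}=-2b(1-q^2)U_{yy}\qquad\text{in }S_{2\delta}.
\]

\subsection*{Step 1. Symmetrization}
Let $p=u_y$. For fixed $x$, let $p^*(x,\cdot)$ be the symmetric decreasing rearrangement of $p(x,\cdot)$ on $\abs y<3\delta x$. Put
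\[
\tilde u(x,y)=\int_0^yp^*(x,h)\,dh,\qquad\tilde v=\tilde u-U .
\]
Let $D(x,\sigma)=\frac12\abs{\{y:p(x,y)>\sigma\}}$ and $d(x,y)=D(x,p(x,y))$. The function $p(x,\cdot)$ is analytic and nonconstant. So $d(x,\cdot)$ is equimeasurable with $\abs y$, and $p=p^*(x,d)$. For $\phi$ even in $y$, write $\phi^\sharp(x,y)=\phi(x,d(x,y))$.

The function $U_y$ is its own rearrangement, and rearrangement is a contraction in $L^2$ and in $L^\infty$. Hence on each vertical segment
\begin{equation}\label{contr}
\int\tilde v_y^2\,dy\le\int v_y^2\,dy,\qquad\tilde v_y=o(1).
\end{equation}
Also,
\begin{equation}\label{vy}
v_y(x,y)-\tilde v_y(x,d)=U_y(x,d)-U_y(x,y),
\end{equation}
and the right side is at least $c\abs{d^2-y^2}/x^2$ in absolute value. Therefore
\begin{equation}\label{dy}
d-\abs y=o(1)\,x,\qquad\int_{d\ge\delta x/4}(d-\abs y)^2\,dy\le Cx^2\int v_y^2\,dy .
\end{equation}
In particular, for $h\le\frac52\delta x$ the set $E_h=\{y:d(x,y)<h\}$ stays away from the ends of the segment. We consider only such $h$.

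For all but finitely many $h$, the level set $\{d=h\}$ consists of an even number $N\ge2$ of points $y_i$ at which $p_y\ne0$. Put $\omega_i=\abs{p^*_y(x,h)}/(2\abs{p_y(x,y_i)})$. Differentiating $D(x,p^*(x,h))=h$ and changing variables, we obtain
\begin{equation}\label{level}
\sum\omega_i=1,\qquad p_x^*(x,h)=\sum\omega_i\,p_x(x,y_i),\qquad\int f\,dy=2\int\sum\omega_if(y_i)\,dh .
\end{equation}
The function $p^*$ is Lipschitz in this region.

If $w$ and $w_y$ are Lipschitz, and $\phi$ is Lipschitz with compact support, define
\[
\langle J(w),\phi\rangle=\int w_x\,(\phi_xw_{yy}-\phi_yw_{xy}).
\]
This equals $\int\phi J(w)$ when $w\in C^{1,1}$, and it is continuous under mollification of $w$. Thus the first identity in \eqref{null} remains valid for such functions in the weak sense. We claim that
\begin{equation}\label{Jstar}
\langle J(\tilde u),\phi\rangle=\int\phi^\sharp J(u)
\end{equation}
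whenever $\phi$ is even in $y$, is $C^1$ on $y\ge0$, and is supported in $\overline{S_{2\delta}}\cap\{\abs t\le3\}$.

To see this, let $\Phi(x,\sigma)$ be smooth, with $\Phi(x,p)$ compactly supported in the sector. Integration by parts and a change of variables give
\[
\int\Phi(x,p)J(u)=\int u_x\,\Phi_x(x,p)\,p_y=-2\iint\Phi_x\,Q\,d\sigma\,dx,\qquad Q=\frac12\int_{p>\sigma}p_x\,dy .
\]
The function $D$ is continuous. In the relevant range it belongs to $W^{1,1}$, since $-2D_\sigma$ and $2D_x$ are the images of $dx\,dy$ and $p_x\,dx\,dy$ under the map $(x,p)$, whose Jacobian vanishes only on a null set. As $Q$ is bounded, the formula extends by mollification to $\Phi=\phi(x,D(x,\sigma))$. Now substitute $\sigma=p^*(x,h)$. Then $Q=\tilde u_x(x,h)$ by \eqref{level}, and $D_x\abs{p_y^*}=p_x^*$. This proves \eqref{Jstar}.

\subsection*{Step 2. The symmetrized density}
Let $X_i$ be $D^2u(x,y_i)$, with the signs of both diagonal entries reversed if $p_y(x,y_i)>0$. This preserves the norm and the determinant. Define a function $\tilde e$, even in $y$, by
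\[
\tilde e(x,h)=\beta\Big(J(U)-\sum\omega_i\det X_i\Big)+2n^{12}p_x^*+n^{22}p_y^*,\qquad0<h<2\delta x,
\]
with all coefficients evaluated at $(x,h)$. By \eqref{e}, \eqref{level}, \eqref{Jstar}, and $n^{11}=0$,
\begin{equation}\label{etilde}
\int\zeta\chi\tilde e=\int\tilde v\,\dv^2(\zeta\chi\ba)+\langle J(\tilde v),\zeta\chi\beta\rangle .
\end{equation}
Since $\sum\omega_i\abs{p_y(x,y_i)}=\frac N2\abs{p_y^*}$, we also have
\begin{equation}\label{esum}
\tilde e=\sum\omega_i\,e\big((x,h);X_i\big)+b(1-q^2)(N-2)\abs{U_{yy}}\abs{p_y^*}\ge0 .
\end{equation}

Let $\kappa(x,h)=\max_i(1-2\omega_i)\in[0,1]$, and note that $\kappa\ge\frac12$ if $N\ge4$. One of the $\omega_i$ equals $(1-\kappa)/2$ and another is at most $(1+\kappa)/2$, so $\sum1/(4\omega_i)\ge1+\kappa^2$. Hence
\begin{multline*}
\sum\omega_i\big(\abs{p_y(x,y_i)}-\abs{U_{yy}}\big)^2+(N-2)\abs{U_{yy}}\abs{p_y^*}\\
=\tilde v_{yy}^2+\abs{p_y^*}^2\Big(\sum\frac1{4\omega_i}-1\Big)\ge\tilde v_{yy}^2+\kappa^2\abs{p_y^*}^2 .
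\end{multline*}
Applying Jensen's inequality to the off-diagonal entries, we arrive at
\begin{equation}\label{coerc}
\tilde e\ge(1-O(\delta^2))\,b\,\big(\tilde v_{yy}^2+2\tilde v_{xy}^2+\kappa^2\abs{p_y^*}^2\big).
\end{equation}
Define
\[
\Sigma=\alpha\int\zeta\Big(1-\sum_S\chi\Big)e+\alpha\sum_S\int\zeta\chi\tilde e\ \ge0 .
\]

\subsection*{Step 3. Return to the original function}
We show that, for $K\ge K(\eta)$,
\begin{equation}\label{back}
\alpha\int_{\bR^2\setminus\cC_\eta}\zeta e_0\le C(\Sigma+\cN^2),
\end{equation}
and that \eqref{Ab} holds with $\Sigma+\cN^2$ in place of $\cS$. The argument takes place on one vertical segment. We write it for $x=1$; the other segments differ by scaling and by factors $x^\alpha\asymp1$. Put $P=\int\chi\tilde e\,dy+\int v_y^2\,dy$. Since $h^2\le CbU_{yy}^2$ at $(1,h)$ and $\abs{U_{yy}}\le\abs{\tilde v_{yy}}+\abs{p_y^*}$, \eqref{coerc} gives
\begin{equation}\label{kappa}
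\int\chi\,h^2\kappa^2\,dh\le CP .
\end{equation}

Let $c(h)=\sup_{E_h}\abs y-h\ge0$. The functions $\sup E_h$ and $-\inf E_h$ are nondecreasing in $h$, and their derivatives have the form $2\omega_i\ge1-\kappa$ almost everywhere. Hence
\begin{equation}\label{cin}
c(h)\le c(h_1)+\int_h^{h_1}\kappa\qquad(h<h_1).
\end{equation}
Let $\delta/2<h<\delta$. If $\kappa\le\frac12$, then all $\omega_i\ge\frac14$ and $c^2\le4\sum\omega_i(\abs{y_i}-h)^2$. Otherwise $c\le3\delta\le12h\kappa$. So $\int_{\delta/2}^\delta c^2\le CP$ by \eqref{dy} and \eqref{kappa}. Averaging \eqref{cin} over $h_1\in(\delta/2,\delta)$ and using Hardy's inequality, we get $\int_0^\delta c^2\le CP$.

We always have $\abs{y_i}-h\le c$. If $N=2$, then $E_h$ is an interval of length $2h$, and $h-\abs{y_i}\le c$. If $N\ge4$, then $h-\abs{y_i}\le2h\kappa$. With \eqref{dy}, this proves
\begin{equation}\label{dall}
\int(d-\abs y)^2\,dy\le CP .
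\end{equation}

Let $h\ge\eta/2$ and let $K$ be large. Then $b(1,h)\ge\frac12$ and $\abs{D^2U(1,h)}\le Ch$. If $N=2$, the interval $E_h$ contains $0$ by \eqref{dy}, so $y_ip_y(1,y_i)<0$. The matrix $D^2U(1,y)$ is uniformly Lipschitz for $y>0$, and its diagonal changes sign with $y$. Therefore, for every $N$,
\[
e_0(1,y_i)\le C\Big(e\big((1,h);X_i\big)+(h-\abs{y_i})^2+h^2\kappa^2\Big),
\]
where the last term covers the case $N\ge4$. By \eqref{esum}, \eqref{kappa}, and \eqref{dall}, $\int_{\abs y\ge\eta}\chi^\sharp e_0\,dy\le CP$. Since $1-\chi+\chi^\sharp\ge\frac12$, integration in $x$ gives \eqref{back}.

Finally, if $\abs y<\eta$, then $d<2\eta$, and the right side of \eqref{vy} is at most $C\eta\abs{d-\abs y}$ in absolute value. By the Cauchy--Schwarz inequality,
\[
\int_0^{2\eta}\abs{\tilde v_y(h)-\tilde v_y(2\eta)}^2\,dh\le2\eta\int_0^{2\eta}h\,\tilde v_{yy}^2\,dh\le C\eta^2\int_0^{2\eta}b\,\tilde v_{yy}^2\,dh .
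\]
Thus $\int_{\abs y<\eta}\abs{v_y-\tilde v_y(2\eta)}^2dy\le C\eta^2P$, which gives the stated form of \eqref{Ab}.

\subsection*{Step 4. A Hardy inequality near the nodal line}
Let $B$ be the function that is even in $y$, vanishes for $\tau\ge2\delta$, and satisfies $B_y=\chi\beta_y$ for $y>0$. It is homogeneous of degree $-2\alpha$. We claim that, if $\delta$ is small,
\begin{equation}\label{hardy}
\alpha\langle J(\tilde v),\zeta B\rangle\le\frac9{10}\,\alpha\int\zeta\chi\tilde e+C\cN^2 .
\end{equation}

Let $w$ be smooth and odd in $y$. In this step we put $s=\log x$, $w=xg(s,\tau)$, and $\hat\zeta(s)=\zeta x^{-2\alpha}$. The letters $B$ and $\beta$ denote the profiles on $x=1$, and integrals are over $0<\tau<2\delta$ and the support of $\hat\zeta$. We have
\[
w_y=g_\tau,\quad xw_{yy}=g_{\tau\tau},\quad xw_{xy}=g_{s\tau}-\tau g_{\tau\tau},\quad x^2J(w)=g_{s\tau}^2-(g_s+g_{ss})g_{\tau\tau}.
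\]
Put $Y=g_\tau-g/\tau$. Then $\tau g_{\tau\tau}=(\tau Y)_\tau$, $(g/\tau)_\tau=Y/\tau$, and $g=Y=0$ at $\tau=0$. Integrating by parts, we find that one half of $\langle J(w),\zeta B\rangle$ equals
\begin{align*}
I&=\iint\tfrac12\hat\zeta B\,(g_s^2)_{\tau\tau}+(\hat\zeta'-\hat\zeta)B\,g_sg_{\tau\tau}\\
&=\iint\tfrac12\hat\zeta B''g_s^2+(\hat\zeta-\hat\zeta')B'g_sY+\tfrac12(\hat\zeta''-\hat\zeta')BY^2 .
\end{align*}
There is no contribution from the corner of $B$ at $\tau=0$, because $w$ vanishes there. This is the reason for the symmetrization.

We have $B'=\chi\beta'$ and $B''=\chi\beta''+\chi'\beta'$. For small $\delta$ and large $K$,
\[
2\rho^{-3}\le\beta'\le4.1\rho^{-3},\qquad\tfrac12\beta''\le-5.9\,\tau\rho^{-5}+C\rho^{-2}.
\]
Also $\abs B+\rho^{-2}\le CK$, $\abs{\hat\zeta'}\le CK^{-1}\hat\zeta^{1/2}$, and $\abs{\hat\zeta''}\le CK^{-1}$. So the terms with derivatives of $\hat\zeta$ are bounded by $\hat\zeta\chi\rho^{-2}g_s^2+CY^2$. Using
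\[
4.1\rho^{-3}\abs{g_sY}\le5\tau\rho^{-5}g_s^2+0.85\,\frac{Y^2}{\tau\rho},
\]
we obtain
\begin{equation}\label{Ibound}
I\le\iint\hat\zeta\Big[\Big(\frac{C\chi}{\rho^2}-0.9\frac{\chi\tau}{\rho^5}-\frac{\abs{\chi'}}{\rho^3}\Big)g_s^2+0.85\,\frac{\chi Y^2}{\tau\rho}\Big]+C\iint Y^2 .
\end{equation}

Since $\tau g_{\tau\tau}^2\ge Y^2/\tau+(Y^2)_\tau$ and $\chi/\rho$ is nonincreasing,
\[
\int\frac{\chi Y^2}{\tau\rho}\,d\tau\le\int\frac{\chi\tau}\rho\,g_{\tau\tau}^2\,d\tau .
\]
Since $\rho^{-2}=(\tau\rho^{-2})'+2\tau^2\rho^{-4}$ and $\rho\le3\delta$, another integration by parts gives
\[
\int\frac\chi{\rho^2}\,g_s^2\,d\tau\le O(\delta)\int\Big[\Big(\frac{\chi\tau}{\rho^5}+\frac{\abs{\chi'}}{\rho^3}\Big)g_s^2+\frac{\chi\tau}\rho\,g_{s\tau}^2\Big]d\tau .
\]
Finally, $\int Y^2d\tau\le C\int g_\tau^2\,d\tau$ by Hardy's inequality. For small $\delta$, \eqref{Ibound} thus becomes
\[
I\le\iint\hat\zeta\,\frac{\chi\tau}\rho\big(0.85\,g_{\tau\tau}^2+O(\delta)g_{s\tau}^2\big)+C\iint g_\tau^2 .
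\]
By mollification this holds for $w=\tilde v$. Now \eqref{hardy} follows from \eqref{coerc}, \eqref{contr}, and the formula for $b$ in Lemma~\ref{lemU}(iii).

\subsection*{Step 5. Estimate of $\Sigma$}
Let $\Pi=\chi\beta-B$ and $\mathbf m=\chi\ba+\Pi\cof D^2U$. Then $\Pi_y=\beta\chi_y$. In particular $\Pi=\beta-B=c\,x^{-2\alpha}$ in $S_\delta$, with $c=O(K)$. We use \eqref{e} and \eqref{etilde}, split $\chi\beta=B+\Pi$, and apply \eqref{null} to the part containing $\Pi$. The result is
\begin{multline}\label{master}
\frac\Sigma\alpha=\int\zeta\,\ba:D^2v+\int\zeta\Big(\beta-\sum_SB\Big)J(v)\\
+\sum_S\Big(\langle J(\tilde v),\zeta B\rangle+\int(\tilde v-v)\dv^2(\zeta\mathbf m)+\int\zeta(\Pi^\sharp-\Pi)J(u)\Big),
\end{multline}
where \eqref{Jstar} was used in the last term. We multiply by $\alpha$ and consider the five terms in turn. The first equals $\cW_2(u)-\cW_{-3}(u)$, and the third is bounded in \eqref{hardy}.

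For the second, the function $\beta-\sum_SB$ is homogeneous of degree $-2\alpha$ and has size $O(K)$, and its first two angular derivatives are $O(1)$. Since $\alpha K\le C$, the Hessian of $\zeta(\beta-\sum_SB)$ is $O(r^{-2})$. In $S_\delta$ this function depends only on $x$. By \eqref{null}, the second term is $O(\cN^2)$.

For the fourth, note that $\dv^2(\zeta\mathbf m)$ is odd in $y$. In $S_\delta$, since $\dv^2\ba=0$ and $\dv\cof D^2U=0$,
\[
\dv^2(\zeta\mathbf m)=\zeta_{xx}a^{11}+2\zeta_x(\partial_xa^{11}+\partial_ya^{12})+(\zeta\Pi)_{xx}U_{yy}.
\]
Here $a^{11}$ and $a^{12}$ denote entries of $\ba$. This expression is $O(\rho x^{-3})$, because $a^{11}=K\,O_*(\rho)$ and $a^{12}=K\,O_*(\rho^2)$ on $x=1$. For $\delta\le\abs\tau\le2\delta$ we write $\mathbf m=\chi\mathbf n-B\cof D^2U$, which is bounded with two derivatives on $x=1$. Thus
\[
\abs{\dv^2(\zeta\mathbf m)}\le Cx^{-2}\abs{U_{yy}} .
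\]
Let $v^o$ be the odd part of $v$ in $y$. The sets $E_h$ and $(-h,h)$ have the same measure, and $U_y$ decreases in $\abs y$. Hence
\[
0\le2(\tilde v-v^o)(x,h)=\int_{E_h}p\,dy-\int_{-h}^hp\,dy\le\int\big(\abs{v_y}-\abs{U_y(x,y)-U_y(x,h)}\big)_+dy .
\]
The integral of the right side against $\abs{U_{yy}(x,h)}\,dh$ is at most $\int v_y^2\,dy$. So the fourth term is $O(\cN^2)$.

In the fifth term, $\Pi^\sharp-\Pi$ is supported where $d$ and $\abs y$ lie between $\delta x/2$ and $5\delta x/2$, and $\abs{\Pi^\sharp-\Pi}\le CK\abs{d-\abs y}/x$. By \eqref{e0},
\[
\Lambda\abs{J(u)-J(U)}\le e_0+Cx^{-1}\sqrt{e_0}.
\]
By \eqref{dy}, \eqref{back}, and Young's inequality, the contribution of $J(u)-J(U)$ from all four sectors is at most $\Sigma/20+C\cN^2$ for large $K$. To treat $J(U)$, let $\Psi$ be even in $y$ with $\Psi_y=J(U)\Pi_y$. Since $\abs{\partial_yJ(U)}\le CK^{-1}x^{-3}$,
\[
(\Pi^\sharp-\Pi)J(U)=\Psi^\sharp-\Psi+O\big(x^{-4}(d-\abs y)^2\big)
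\]
on that region, and both $\Pi^\sharp-\Pi$ and $\Psi^\sharp-\Psi$ vanish outside it. By equimeasurability, $\int(\Psi^\sharp-\Psi)\,dy=0$. So the contribution of $J(U)$ is $O(\cN^2)$ by \eqref{dy}.

Altogether, \eqref{master} gives
\[
\tfrac1{20}\Sigma\le\cW_2(u)-\cW_{-3}(u)+C\cN^2 .
\]
With $C_0=C+1$ we have $\cS\ge\Sigma/20+\cN^2$, and Step 3 completes the proof. \qed

\section{Proof of Lemma \ref{lemB}}\label{secB}

Suppose that the lemma is false. After scaling to $j=0$, there is a sequence of solutions with $K\to\infty$ for which
\begin{equation}\label{contra}
n_0^2>\tfrac14(n_{-1}^2+n_1^2),\qquad\cS_0\le Cn_0^2 .
\end{equation}
All limits below are along subsequences. We write $u$ for $u_0$ and put
\[
v=u-U,\qquad V=\nabla v/n_0=Pe_r+Te_\theta,\qquad g_*=\tfrac12e^t\sin2\theta .
\]
We regard these as functions of $(t,\theta)$ in the cylinder $Q=(-2,2)\times\mathbb S^1$, and let $Q_\eta$ be the part of $Q$ outside $\cC_\eta$. Note that $n_0\to0$ and that $\nabla v\to0$ uniformly.

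By \eqref{Aa}, $V$ is bounded in $L^2_tH^1_\theta(Q_\eta)$, and the limiting bound is independent of $\eta$. By \eqref{poinc}, $(v-c)/(rn_0)$ has a weak limit $g$ in $L^2(Q)$. Since $\partial_s=\alpha\partial_t$, \eqref{polar} shows that $P\rightharpoonup g$ and $T\rightharpoonup g_\theta$ in each $Q_\eta$. By \eqref{e0} and \eqref{Aa},
\begin{equation}\label{Jlin}
\Lambda r^2\,\frac{J(u)-J(U)}{n_0}+6g_*(T_\theta+P)\to0\quad\text{in }L^1(Q_\eta).
\end{equation}
Also, $\Lambda r^2J(U)\to9g_*^2$ uniformly.

\subsection*{Step 1. Strong convergence away from the axes}
The map
\[
(t,\theta)\mapsto e^t\Gamma(\theta)=g_*e_r+\partial_\theta g_*\,e_\theta
\]
has $\theta$-derivative $-3g_*e_\theta$. It is a diffeomorphism from $\{\sin2\theta\ne0\}$ onto the complement of the axes. Let $\phi$ be smooth with compact support in that complement, and put
\[
\mu(t)=-\int_0^1\!\!\int\phi(p_\sigma)\,V\wedge\partial_\theta p_\sigma\,d\theta\,d\sigma,\qquad p_\sigma=\nabla U+\sigma\nabla v .
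\]
The integrand is supported in a fixed $Q_\eta$. By Stokes' theorem,
\begin{equation}\label{mu}
\mu'(t)=\frac1{\alpha n_0}\int r^2\big(\phi(\nabla u)J(u)-\phi(\nabla U)J(U)\big)\,d\theta .
\end{equation}
By \eqref{Jlin}, $\mu'$ is bounded in $L^1(-2,2)$. Moreover,
\[
\mu-3\int\phi(e^t\Gamma)\,g_*P\,d\theta\to0\quad\text{in }L^2(-2,2).
\]
Thus $\int\Psi P\,d\theta$ converges strongly in $L^2(-2,2)$ for every test function $\Psi$ supported in $\{\sin2\theta\ne0\}$. Together with the bound for $P_\theta$, this shows that $P\to g$ strongly in $L^2(Q_\eta)$.

By \eqref{polar}, $\alpha T_t+T=P_\theta$. We test this equation in $\theta$ and solve it in $t$. Using the bound for $T_\theta$, we conclude that $T\to g_\theta$ strongly in $L^2(Q_\eta\cap\{t>-\frac32\})$.

\subsection*{Step 2. The limit equation}
Suppose now that $\phi(e^t\Gamma)$, which we also denote by $\phi$, is supported in $\abs t<2$. Then $\int\mu'\,dt=0$ for large $K$. Passing to the limit in \eqref{mu} and using the chain rule gives
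\[
\iint9g_*\phi_t\,g+3\phi_\theta\,(g\,\partial_\theta g_*-g_*g_\theta)-6\phi\,g_*(g_{\theta\theta}+g)=0 .
\]
With $\Psi=g_*\phi$, this reads $\iint9\Psi_tg-3\Psi(g_{\theta\theta}+g)=0$. Hence, off the axes,
\begin{equation}\label{heat}
3g_t+g_{\theta\theta}+g=0 .
\end{equation}

\subsection*{Step 3. Behavior on the axes}
In $S_\delta$ we use the coordinates $(\alpha\log x,\tau)$, and note that $\alpha\log x-t\to0$. The functions $v_y/n_0=\partial_\tau\big((v-c)/(xn_0)\big)$ are bounded in $L^2$. They converge weakly to $Y=\partial_\tau(g/\cos\theta)$, so $g$ has no jump at $\tau=0$. By Step 1, the convergence is strong away from $\tau=0$ for $\abs t\le\frac54$.

By \eqref{Ab}, the squared $L^2$ norm of $v_y/n_0$ on $\abs\tau<\eta$ is at most $C\eta^2$ plus $C$ times that on $\eta/2<\abs\tau<\eta$. So there is no concentration, and $v_y/n_0\to Y$ strongly for $\abs t\le1$.

The estimate \eqref{Ab} also passes to the limit:
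\[
\int_{-2}^2\inf_c\int_{\abs\tau<\eta}\abs{Y-c}^2\,d\tau\,dt\le C\eta^2 .
\]
Since $Y\in L^2_tH^1_\tau$ on each side of $\tau=0$, a jump of $Y$ would make the left side at least a positive multiple of $\eta$ for small $\eta$. Therefore $g\in L^2_tH^2_\theta(Q)$, and \eqref{heat} holds in all of $Q$.

\subsection*{Step 4. Conclusion}
By \eqref{heat},
\[
e^{-t}g=\sum_{k\ge0}e^{(k^2-4)t/3}g_k(\theta),
\]
where $g_k$ has frequency $k$. The limits of $\cT h/r$ are exactly the terms of $g$ with $k=1,2$. For $i=-1,0,1$ let
\[
d_i^2=\sum_{k\ne1,2}\norm{g_k}_{H^1}^2\int_{i-1}^{i+1}e^{2(k^2-4)t/3}\,dt .
\]
Since $\abs{k^2-4}\ge4$ in this sum,
\[
d_{-1}^2+d_1^2\ge2\cosh(8/3)\,d_0^2\ge14\,d_0^2 .
\]

In the limit, the component of the gradient that $\nabla'$ omits in $S_\delta$ is $g\cos\theta-g_\theta\sin\theta$. Its squared norm on that arc is $O(\delta)\norm g_{H^1}^2$. We take $\delta$ so small that, for every function on the circle, the four omitted parts together amount to at most half of the squared $H^1$ norm.

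The minimality of $n_0$, \eqref{tangent}, and the strong convergence now give $d_0\ge1$. On the other hand, \eqref{param}, \eqref{tangent}, and weak lower semicontinuity give
\[
\liminf\frac{n_{\pm1}^2}{n_0^2}\ge\frac{d_{\pm1}^2}2 .
\]
Hence $\liminf(n_{-1}^2+n_1^2)/n_0^2\ge7$, which contradicts \eqref{contra}. \qed

\section{Appendix}

We prove Lemma~\ref{lemU}. Homogeneous solutions of extremal equations in sectors are classical \cite{Mil}, and their role in this problem was identified in \cite{BK}. We need a parametrization that is uniform in $K$.

Put $\lambda=\alpha M^2$. Let $\psi(\theta)$ and $R(\theta)$ solve
\[
\psi'=1+\lambda\nu(\psi)^2,\quad\psi(0)=0,\qquad R'=-\lambda\nu R\cos\psi\,\operatorname{sgn}\sin\psi,\quad R(0)=1 .
\]
By \eqref{alpha}, $\psi(\pi/4)=\pi/2$, and $R$ is even about $0$ and about $\pi/4$. Define
\[
U=r^{1+\alpha}\Phi(\theta),\qquad\Phi=R\sin\psi/(1+\alpha).
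\]
We compute in the first quadrant, with $S=\sin\psi$ and $\varsigma=(S^2+4M^{-2})^{1/2}=2\nu-S$. Since $\nu^2-S\nu=M^{-2}$, we have $\Phi'=R\cos\psi$, so $\Phi\in C^{1,1}(\mathbb S^1)$. On the unit circle the entries of $H=H[U]$ are
\begin{equation}\label{HU}
H_{11}=\alpha RS,\qquad H_{12}=\alpha R\cos\psi,\qquad H_{22}=-\lambda R\nu-\alpha RS .
\end{equation}
Thus $-\det H=(\alpha MR\nu)^2=M^{-2}(\operatorname{tr}H)^2$, which means that $\abs{D^2U}^2=\Lambda J(U)$. It follows that $\ba:D^2U=0$ for any $b$.

In the first quadrant define
\[
b=r^{-2\alpha}\mu\,S/\varsigma,\qquad\text{where}\quad\mu'/\mu=2\alpha\cos\psi/\varsigma,\quad\mu(\pi/4)=1,
\]
and extend $b$ and $\mu$ evenly. For a function $f(\theta)$, the expression $\ba:D^2(r^{1+\alpha}f)$ on the unit circle is a second-order operator in $f$ that annihilates $\Phi$. By \eqref{HU}, the coefficients of $f''$ and $f'$ are $\lambda(1+\alpha)\mu\Phi$ and $\lambda(1+\alpha)\mu'\Phi$. So it equals
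\[
\lambda(1+\alpha)\big(\mu(\Phi f'-\Phi'f)\big)',
\]
and its integral over the circle is zero. Given $\phi\in C_c^\infty(\bR^2\setminus\{0\})$, apply this to the homogeneous function $\int_0^\infty\sigma^{-2-\alpha}\phi(\sigma z)\,d\sigma$. We obtain $\int\ba:D^2\phi=0$. Since $b$ vanishes on the axes, $\ba$ is locally Lipschitz. This proves (i).

Next, $S^2\le\nu^2\le S^2+2M^{-2}$, and the mean of $(1+\lambda\sin^2\psi)^{-1}$ is $(1+\lambda)^{-1/2}$. So \eqref{alpha} gives first $\lambda\le3$ and then $\lambda=3+O(K^{-1})$. On $[0,\pi/4]$ we have $S\asymp\tau$ and $\nu\asymp\varsigma\asymp\rho$. Moreover,
\[
0\le\nu-S\le\frac C{K\rho},\qquad0\le1-\frac S\varsigma\le\frac C{K\rho^2},\qquad\mu=1+O\Big(\frac{\log K}K\Big).
\]
The limiting system, with $\lambda=3$ and $\nu=S$, is solved by $R\sin\psi=\frac12\sin2\theta$ and $R\cos\psi=\cos2\theta$. By Gronwall's inequality, $\psi$ and $R$ differ from this solution by $O(K^{-1}\log K)$. Hence the three differences in (ii) are bounded pointwise by $C(\log K+\rho^{-1})/K$. This proves (ii).

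For (iii), both $\nu$ and $\varsigma$ satisfy $\abs{\partial_\psi^jf}\le C_j\varsigma^{1-j}$. The differential equations then give successively
\[
\nu,\varsigma=O_*(\rho),\qquad S_\tau=1+O_*(\rho^2),\qquad R=1+O_*(\rho^2),\qquad\Lambda\mu_\tau=O_*(\rho^{-1}).
\]
Since $\alpha\le C\rho^2$, \eqref{HU} yields $H_{11}=O_*(\rho^3)$, $H_{12}=O_*(\rho^2)$, and $H_{22}=-\lambda\nu+O_*(\rho^3)$. Rotating to Cartesian coordinates gives the assertions about $D^2U$. Those about $b$ follow by the chain rule from
\[
\frac d{dS}\frac S\varsigma=\frac4{M^2\varsigma^3},\qquad\frac{d^2}{dS^2}\frac S\varsigma=-\frac{12S}{M^2\varsigma^5}.
\]
The lemma is proved.

Finally, we check that $\alpha_K$ is the extremal homogeneous exponent. Let $u=r^{1+\gamma}\Phi$ be any nonzero solution with $\gamma>0$. Its gradient has isolated zeros, so on the unit circle we may write $\nabla u=R(\sin\psi\,e_r+\cos\psi\,e_\theta)$ with $R>0$. Put $m=J(u)/(\gamma R)^2$. Then \eqref{polar} gives
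\[
\psi'=1+\gamma m,\qquad\gamma R\,(m-1)=-\sin\psi\,\Delta u .
\]
Since $\abs{\Delta u}\le M\sqrt{J(u)}$, we get $\abs{m-1}\le M\abs{\sin\psi}\sqrt m$, and so $0<m\le M^2\nu^2$. The increment of $\psi$ around the circle is a multiple of $2\pi$ that exceeds $2\pi$. By \eqref{alpha}, $\gamma\ge\alpha_K$.

\end{document}
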